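\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ccF}{\mathscr{F}}
\newcommand{\ccH}{\mathscr{H}}
\newcommand{\ccX}{\mathscr{X}}
\newcommand{\ee}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{\textbf{\textsc{On the observability of the genealogy of superprocesses}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
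\maketitle

\begin{abstract}
A super-Brownian motion records where the individuals of a branching population are, but not how they are related. For every dimension $d$ and every critical or sub-critical branching mechanism $\Psi$, we prove that the genealogy is nevertheless a measurable function of the superprocess if and only if $\int_0^1\Psi(r^{2-d})\,r^{d-1}dr=\infty$. The same test decides whether the Eve of the population can be identified. For the quadratic mechanism the condition reads $d\geq 4$, which settles the critical case left open by Barlow and Perkins in 1994.
\end{abstract}

\section{Introduction}

Superprocesses go back to Watanabe \cite{Wat} and Dawson \cite{Daw}. They describe a continuous population whose size is a continuous state branching process (CSBP) and whose members move independently in space. The state $X_t$ of a super-Brownian motion is the measure on $\R^d$ formed by the positions of the individuals alive at time $t$. The genealogy is carried by a richer object, the historical process $H$ of Dawson and Perkins \cite{DP} and Dynkin \cite{Dyn}, in which each individual remembers the path followed by its ancestors. The question addressed here is the following: \textit{can an observer who sees the whole trajectory of $X$, and nothing else, find out who descends from whom?}

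Duquesne and Labb\'e \cite{DL} determined, for all branching mechanisms, when the population ends up descending from a single ancestor, its Eve; see Tribe \cite{Tri} for the quadratic case. Labb\'e \cite{Lab1,Lab2} used the Eves to construct the lookdown genealogy pathwise from a flow of measure-valued processes. In his setting individuals inherit the label of their ancestor, so that families are visible. When only positions are seen, it is not clear that the families, or even the Eve, can be identified. This problem was raised by Barlow and Perkins \cite{BP}. For quadratic branching they proved that $H$ can be recovered from $X$ if $d\geq5$, they outlined a proof that it cannot if $d\leq3$, and they left the dimension $4$ unresolved. They also gave some extensions to stable branching. To our knowledge the critical case has remained open. We solve the problem in all dimensions, with no regularity assumption on the branching mechanism.

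Let us fix the setting; we refer to Li \cite{Li} for background. The branching mechanism is
\begin{equation}\label{LK}
\Psi(\lambda)=\alpha\lambda+\beta\lambda^2+\int_{(0,\infty)}\pi(dr)\,\big(e^{-\lambda r}-1+\lambda r\big),\qquad \lambda\in[0,\infty),
\end{equation}
where $\alpha,\beta\geq0$ and $\int(r\wedge r^2)\,\pi(dr)<\infty$. \textit{Throughout, $\Psi$ is not linear.} It is of infinite variation type if $\beta>0$ or $\int_{(0,1)}r\,\pi(dr)=\infty$. We write $\la\mu,f\ra$ for the integral of $f$ against a finite measure $\mu$, and $|\mu|$ for the mass of $\mu$. A \textit{superprocess} started from $\mu$ is a cadlag Markov process $X$ with values in the finite measures on $\R^d$, whose law $\bbP_\mu$ is characterised by
$$\bbE_\mu\big[e^{-\la X_t,f\ra}\big]=e^{-\la\mu,v_t\ra},\qquad \partial_tv=\tfrac12\Delta v-\Psi(v),\quad v_0=f\geq 0 .$$
Its mass $|X|$ is a CSBP with mechanism $\Psi$. The sum of two independent superprocesses is a superprocess.

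The state $H_t$ of the historical process is a finite measure on the continuous paths $w:[0,t]\to\R^d$, and $X_t$ is its image under $w\mapsto w(t)$. We denote by $(\ccH_t)$ and $(\ccX_t)$ the completed filtrations generated by $H$ and $X$. The only property of $H$ that we use is the \textit{branching property} \cite{DP,Dyn}: for $s\geq0$ and a Borel set $G$ of paths indexed by $[0,s]$, put
\begin{equation}\label{branch}
Z_t=H_{s+t}\big(w_{|[0,s]}\in G\,;\,w(s+t)\in\cdot\,\big),\qquad Y_t=X_{s+t}-Z_t\,;
\end{equation}
then, conditionally on $\ccH_s$, (a version of) $(Y,Z)$ has law $\bbP_{Y_0}\otimes\bbP_{Z_0}$.

\begin{definition}
The genealogy is \textit{observable} if $\ccH_t=\ccX_t$ for all $t\in[0,\infty)$. An event is observable if it belongs to $\ccX_\infty$.
\end{definition}

Given two populations $Y$ and $Z$, we say that $Y$ \textit{prevails} over $Z$ if $|Y_t|/|Y_t+Z_t|$ tends to $1$ as $t$ increases to the (possibly infinite) extinction time of $Y+Z$. When $\Psi$ is of infinite variation type, Theorem 2 (\textit{i}) and (\textit{iii-a}) of \cite{DL} provide an Eve, who is uniformly distributed among the ancestors by exchangeability. Thus,
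\begin{equation}\label{eve}
\textrm{under $\bbP_{\mu_1}\otimes\bbP_{\mu_2}$, a.s.~$Y$ or $Z$ prevails, and $Y$ does so with probability }\frac{|\mu_1|}{|\mu_1|+|\mu_2|}\,.
\end{equation}
We say that \textit{the Eve is born in} a Borel set $A\subset\R^d$ if the descendants of the ancestors located in $A$ at time $0$ prevail over the rest of the population.

Our results are expressed in terms of the integral
$$\cI(\Psi,d)=\int_0^1\Psi\big(r^{2-d}\big)\,r^{d-1}\,dr\ \in(0,\infty].$$
The first one says when two populations can be told apart after they have been superposed.

\begin{theorem}\label{two}
Let $Y$ and $Z$ be independent superprocesses started from non-zero finite measures $\mu_1$ and $\mu_2$, and let $X=Y+Z$.
\begin{itemize}
\item[(i)] If $\cI(\Psi,d)<\infty$, then for no $T>0$ is $(Y_t)_{t\in[0,T]}$ a.s.~equal to a measurable function of $X$. If moreover $\Psi$ is of infinite variation type, neither is the indicator of the event that $Y$ prevails over $Z$.
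\item[(ii)] If $\cI(\Psi,d)=\infty$ and if $\mu_1,\mu_2$ are mutually singular, then $Y$ is a.s.~equal to a measurable function of $X$.
\end{itemize}
\end{theorem}

The main result of the paper is the following classification.

\begin{theorem}\label{main}
Let $d\geq1$, let $\Psi$ be a non-linear mechanism of the form (\ref{LK}), and let the historical process start from a non-zero finite measure $\mu$.
\begin{itemize}
\item[(i)] Suppose that $\cI(\Psi,d)<\infty$.
\begin{itemize}
\item[(i-a)] The genealogy is not observable: $\ccH_t\neq\ccX_t$ for every $t>0$.
\item[(i-b)] If $\Psi$ is of infinite variation type and $0<\mu(A)<|\mu|$, the event that the Eve is born in $A$ is not observable.
\end{itemize}
\item[(ii)] Suppose that $\cI(\Psi,d)=\infty$.
\begin{itemize}
\item[(ii-a)] The genealogy is observable.
\item[(ii-b)] There is an Eve, and for every Borel set $A$ the event that she is born in $A$ is observable.
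\end{itemize}
\end{itemize}
\end{theorem}

For $\Psi(\lambda)=\lambda^2$, the genealogy is therefore observable iff $d\geq4$. For $\Psi(\lambda)=\lambda^c$, $c\in(1,2]$, it is observable iff $d\geq 2c/(c-1)$. If $\Psi(\lambda)\asymp\lambda^2/(\log\lambda)^{c}$ at infinity and $d=4$, it is observable iff $c\leq1$. For $\Psi(\lambda)=(1+\lambda)\log(1+\lambda)$, which is Neveu's mechanism conditioned on extinction, there is an Eve, but she cannot be identified in any dimension. Case (\textit{ii}) contains populations that never die out: take $d=6$, $\alpha=\beta=0$ and $\pi=\sum_kr_k^{-3/2}\delta_{r_k}$, with $r_k$ decreasing fast enough.

\begin{remark}
Let $\Psi$ be a conservative super-critical mechanism in the sense of \cite{DL} whose largest root $\gamma$ is finite. Conditioning the mass to tend to $0$ replaces $\Psi$ by $\Psi(\gamma+\cdot)$, which is of the form (\ref{LK}). On $\ccH_t$ this conditioning has the strictly positive density $\exp(\gamma|\mu|-\gamma|X_t|)$. Hence (\textit{i-a}) and (\textit{ii-a}) hold for $\Psi$ as well, with the test $\cI(\Psi(\gamma+\cdot),d)$.
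\end{remark}

Let us comment on the proofs. When $\cI(\Psi,d)<\infty$, an ancestral line of $Y$ collides with individuals of $Z$. Such collisions are the obstruction pointed out in \cite{BP}, and they are studied in the quadratic case by Evans and Perkins \cite{EP}. We show that the progeny of the line after a collision can be handed over from $Y$ to $Z$ without leaving the class of laws that are absolutely continuous with respect to $\bbP_{\mu_1}\otimes\bbP_{\mu_2}$. The integral test enters through a size-biasing argument in the manner of Lyons, Pemantle and Peres \cite{LPP}. For $d\geq3$, it is also the condition of B\'enilan and Brezis \cite{BB} for the equation $-\Delta u+\Psi(u)=\delta_0$ to have a solution.

The divergent case is the heart of the paper. The two populations may still meet: they do so for quadratic branching in dimensions $4$ and $5$ \cite{BEP}. Following the principle of Yamada and Watanabe \cite{YW}, we take two conditionally independent decompositions $X=Y+Z=Y'+Z'$ and we study the part of $Y$ that the second one attributes to $Z'$. The rate at which this part is created can be computed either from $Y$ or from $Z$, so it is controlled by whichever is locally smaller. Averaging over everything except $Z$, we obtain a bounded function that solves the heat equation up to a source located near $Z$. At criticality, the integral of our bound on this source along a Brownian path does not tend to $0$ in mean. We prove that it does in probability, and this suffices because the function is bounded. That estimate adapts the test function method for removable singularities (see Baras and Pierre \cite{BaP}), with a cut-off built recursively from $\Psi$.

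Section \ref{prelim} collects the Palm formula and the martingale measure of a superprocess, and proves an estimate on fractional moments of the local mass. Theorem \ref{two} (\textit{i}) is proved in Section \ref{convsec} and Theorem \ref{two} (\textit{ii}) in Section \ref{divsec}. The latter rests on Lemma \ref{tube}, which is established last, in Section \ref{tubesec}. Theorem \ref{main} is deduced in Section \ref{mainsec}.

\section{Preliminary results.}\label{prelim}

We set $F(\lambda)=\Psi(\lambda)/\lambda$. This function is continuous and strictly increasing, it grows at most linearly, and it is unbounded iff $\Psi$ is of infinite variation type. Since $\Psi'$ is nonnegative, non-decreasing and concave, and since $e^{-y}-1+y\geq(y\wedge y^2)/3$, we have for all $\lambda,\lambda'>0$,
\begin{equation}\label{elem}
\Psi'(\lambda)\leq2F(\lambda),\quad \Psi'(\lambda')\leq\Psi'(\lambda)\Big(1+\frac{\lambda'}{\lambda}\Big),\quad
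\beta\lambda^2+\int\pi(dr)\,\big(\lambda r\wedge(\lambda r)^2\big)\leq3\Psi(\lambda).
\end{equation}
If $d\leq 2$, then $\cI(\Psi,d)<\infty$. If $d\geq3$, a change of variable gives
\begin{equation}\label{test}
\cI(\Psi,d)=\frac12\int_0^1F\big(r^{1-d/2}\big)\,dr=\frac\kappa2\int_1^\infty F(\lambda)\,\lambda^{-1-\kappa}\,d\lambda,\qquad\textrm{where}\quad\kappa:=\frac2{d-2}\,.
\end{equation}
In particular, $\cI(\Psi,d)=\infty$ forces $d\geq4$ and $\Psi$ to be of infinite variation type.

We denote by $p_t$ the Brownian transition density, by $P_t$ its semigroup and by $\Pi_\mu$ the Wiener measure with initial measure $\mu$. We put $\mu p_t(y)=\int\mu(dx)p_t(y-x)\leq|\mu|\,t^{-d/2}$. Recall that
\begin{equation}\label{mean}
\bbE_\mu\big[X_t(dy)\big]=e^{-\alpha t}\,\mu p_t(y)\,dy .
\end{equation}
The letter $C$ stands for finite constants whose value may change from line to line.

\subsection{Occupation measures and the Palm formula.}

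We identify a cadlag measure-valued path $X$ with its occupation measure $X_t(dx)dt$, which belongs to the Polish space of Radon measures on $[0,\infty)\times\R^d$ with the vague topology. This identification is injective and Borel, so it does not affect questions of measurability. For a bounded measurable $f\geq0$ on $[0,T]\times\R^d$ one has (see \cite{Li}, Chapter 5)
\begin{equation}\label{lap}
\bbE_\mu\Big[e^{-\int_0^T\la X_t,f_t\ra dt}\Big]=e^{-\la\mu,u_0\ra},\qquad\textrm{where}\quad u_s=\int_s^TP_{t-s}\big(f_t-\Psi(u_t)\big)\,dt ,
\end{equation}
and $u$ is nonnegative and bounded.

Let $\xi$ be a continuous path indexed by $[a,b]$. Let $\sum_i\delta_{(s_i,X^i)}$ be a Poisson point measure with intensity
$$\un_{[a,b]}(s)\,ds\,\Big(2\beta\,\mathbb N_{\xi_s}+\int_{(0,\infty)}r\,\pi(dr)\,\bbP_{r\delta_{\xi_s}}\Big),$$
where $\mathbb N_x$ is the cluster measure of the superprocess at $x$ (it is only needed if $\beta>0$). The \textit{immigration along $\xi$} is the process $I^{\xi,a,b}_t=\sum_{s_i\leq t}X^i_{t-s_i}$. Its mass is a CSBP with immigration mechanism $\Psi'-\alpha$ during $[a,b]$, and a CSBP afterwards. With $f$ and $u$ as in (\ref{lap}) and $b\leq T$,
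\begin{equation}\label{lapI}
\bE\Big[e^{-\int_0^T\la I^{\xi,a,b}_t,f_t\ra dt}\Big]=\exp\Big(-\int_a^b\big(\Psi'(u_s(\xi_s))-\alpha\big)ds\Big).
\end{equation}
The classical \textit{Palm formula} (see \cite{Eva,LRS}) states that for nonnegative measurable $g$ and $\Phi$,
\begin{equation}\label{palm}
\bbE_\mu\big[\la X_t,g\ra\,\Phi(X)\big]=e^{-\alpha t}\int\Pi_\mu(d\xi)\,g(\xi_t)\,\bE\big[\Phi\big(X+I^{\xi,0,t}\big)\big],
\end{equation}
where, on the right, $X$ has law $\bbP_\mu$ and is independent of the immigration. It is obtained for the exponential functionals (\ref{lap}) by adding a term $\ee\la X_t,g\ra$ in the exponent, differentiating at $\ee=0$, and using the Feynman--Kac formula and (\ref{lapI}).

\subsection{Martingale measures.}

Let $(\ccF_t)$ be a filtration satisfying the usual conditions. An adapted process $X$ is an \textit{$(\ccF_t)$-superprocess} if for every $s$, conditionally on $\ccF_s$, $X_{s+\cdot}$ has law $\bbP_{X_s}$. An adapted couple $(Y,Z)$ is an \textit{$(\ccF_t)$-pair} if for every $s$, conditionally on $\ccF_s$, $(Y_{s+\cdot},Z_{s+\cdot})$ has law $\bbP_{Y_s}\otimes\bbP_{Z_s}$. In this case $Y$, $Z$ and $Y+Z$ are $(\ccF_t)$-superprocesses. Initial values are taken to be deterministic.

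We recall the martingale problem for an $(\ccF_t)$-superprocess $X$ from \cite{ER} and \cite{Li}, Chapter 7. If $g\geq0$ is a smooth function of $(t,x)$ that is bounded together with its derivatives, then
\begin{equation}\label{expmg}
e^{-\la X_t,g_t\ra}-\int_0^te^{-\la X_r,g_r\ra}\big\la X_r,\Psi(g_r)-(\partial_r+\tfrac12\Delta)g_r\big\ra\,dr\quad\textrm{is a martingale.}
\end{equation}
Next, let $g=g_r(y)$ be a bounded predictable random function that vanishes after some deterministic time. Its integral $M^X(g)$ against the martingale measure of $X$ is the terminal value of the sum of two martingales. The first one is continuous, with bracket $2\beta\int\la X_r,g_r^2\ra dr$. The second one is the compensated sum of the quantities $\ell\, g_r(y)$ over the jumps $X_r-X_{r-}=\ell\delta_y$, which have compensator $dr\,X_r(dy)\,\pi(d\ell)$. The map $M^X$ is linear, and on a fixed time interval it turns bounded pointwise convergence into convergence in $L^1$. If $g$ is \textit{elementary}, that is $g_r(y)=U\un_{(a,b]}(r)f(y)$ with $U$ bounded and $\ccF_a$-measurable and $f\in C^2_b(\R^d)$, then
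\begin{equation}\label{elemint}
M^X(g)=U\Big(\la X_b-X_a,f\ra-\int_a^b\la X_r,\tfrac12\Delta f-\alpha f\ra\,dr\Big).
\end{equation}
Finally, with the notation $L=\partial_r+\frac12\Delta-\alpha$,
\begin{equation}\label{mp}
\forall\psi\in C_c^\infty\big((0,\infty)\times\R^d\big),\qquad\int_0^\infty\la X_r,L\psi_r\ra\,dr+M^X(\psi)=0 .
\end{equation}

\begin{lemma}\label{mm}
Let $(Y,Z)$ be an $(\ccF_t)$-pair and let $g$ be bounded, predictable and null after a deterministic time.
\begin{itemize}
\item[(a)] $M^{Y+Z}(g)=M^Y(g)+M^Z(g)$ and $\bE[M^Y(g)\,|\,Z]=0$.
\item[(b)] If a.s.~$g$ vanishes $Y_r(dy)dr$-almost everywhere, then $M^Y(g)=0$.
\item[(c)] If $|g|\leq\un_{(t,t']\times D}$ for some Borel set $D$, then for every $\lambda>0$,
$$\lambda\,\bE\big[|M^Y(g)|\,\big|\,\ccF_t\big]\leq6\big(R+\sqrt R\,\big),\qquad\textrm{where}\quad R=\Psi(\lambda)\,\bE\Big[\int_t^{t'}Y_r(D)\,dr\,\Big|\,\ccF_t\Big].$$
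\end{itemize}
\end{lemma}

\begin{proof}
By the monotone class theorem, it is enough to check (\textit{a}) for elementary $g$. Additivity is then clear from (\ref{elemint}). Conditionally on $\ccF_a$, the variable $M^Y(g)$ is a centred function of $Y_{a+\cdot}$, so it is independent of $Z_{a+\cdot}$. Since the past of $Z$ is $\ccF_a$-measurable, this proves (\textit{a}).

For (\textit{b}) and (\textit{c}), we bound in $L^2$ the continuous part and the contribution of the jumps of size $\ell\leq1/\lambda$, and we bound in $L^1$ the contribution of the other jumps. Both bounds vanish in case (\textit{b}). In case (\textit{c}), by (\ref{elem}), the first part of $\lambda M^Y(g)$ has conditional variance at most $6R$ and the second has conditional $L^1$ norm at most $6R$.
\end{proof}

\subsection{Fractional moments of the local mass.}\label{fracsec}

In this subsection $\Psi$ is of infinite variation type. We fix a smooth function $\varphi\geq0$ on $\R\times\R^d$ with integral $1$ and compact support in $\{t>0,\ t+|x|<1\}$. We set $\varphi_\rho(t,x)=\rho^{-d-2}\varphi(t/\rho^2,x/\rho)$. For a non-empty compact set $\Gamma\subset\R\times\R^d$ and a scale $\rho>0$, we define
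\begin{equation}\label{kdef}
D_\rho(t,x)=\min_{(r,y)\in\Gamma}\Big(\frac{|t-r|}{\rho^2}+\frac{|x-y|}\rho\Big)\qquad\textrm{and}\qquad k=\varphi_\rho*e^{-D_\rho}.
\end{equation}
A translation by a point of the support of $\varphi_\rho$ changes $D_\rho$ by less than $1$. Hence there is a constant $K>1$, which depends only on $\varphi$, such that
\begin{equation}\label{kbound}
e^{-1-D_\rho}\leq k\leq1\wedge e^{1-D_\rho}\qquad\textrm{and}\qquad\big|(\partial_t+\tfrac12\Delta)k\big|\leq(K-1)\rho^{-2}k .
\end{equation}
We attach to the scale $\rho$ the number $\lambda=\lambda(\rho)$ defined by
\begin{equation}\label{lambda}
\rho^2F(\lambda)=K ,
\end{equation}
and we only consider scales $\rho\leq 1$ so small that $\lambda$ exists and $\lambda\geq1$. One should think of $1/\lambda$ as the mass of a family of diameter $\rho$. In this unit, the local mass of $X$ near $(t,x)$ is
$$S^X(t,x)=\lambda\,\big\la X_t,e^{-|\cdot-x|/\rho}\big\ra .$$
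The next lemma bounds fractional powers of the local mass by a linear functional. It is what allows us to make no use of the support of $X$.

\begin{lemma}\label{frac}
Let $X$ be a superprocess started from $\mu$, let $s>0$ and $b\in\{\frac14,\frac12\}$. Assume that $\Gamma\subset[2s,\infty)\times\R^d$ and set
\begin{equation}\label{Adef}
S_t=\lambda\la X_t,k_t\ra,\qquad A_t=\lambda\rho^{-2}\int_s^t\big\la X_r,k_r^{1/4}\big\ra\,dr .
\end{equation}
There is a constant $C$, depending only on $\varphi$, $s$ and $|\mu|$, such that for every bounded stopping time $\tau\geq s$,
\begin{equation}\label{frac1}
\bE\big[S_\tau^b\big]+\rho^{-2}\,\bE\Big[\int_s^\tau S_r^b\,dr\Big]\leq C\lambda\rho^d+C\,\bE[A_\tau].
\end{equation}
Moreover,
\begin{equation}\label{frac2}
\forall t\geq2s,\ \forall x\in\R^d,\qquad\bE\big[S^X(t,x)^b\big]\leq C\lambda\rho^d .
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta>0$ and $g=\theta\lambda k$. By (\ref{lambda}), $F(g)\geq K\rho^{-2}$ wherever $\theta k\geq1$. Together with (\ref{kbound}), this gives
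$$(\partial_r+\tfrac12\Delta)g-\Psi(g)\leq\rho^{-2}g\,\big(-1+K\un_{\{\theta k<1\}}\big).$$
Optional stopping in (\ref{expmg}) then yields
$$\bE\big[1-e^{-\theta S_\tau}\big]+\rho^{-2}\bE\int_s^\tau\theta S_re^{-\theta S_r}dr\leq\bE\big[1-e^{-\theta S_s}\big]+K\lambda\rho^{-2}\,\bE\int_s^\tau\big\la X_r,\theta k_r\un_{\{\theta k_r<1\}}\big\ra dr .$$
We integrate against $\theta^{-1-b}d\theta$. Up to positive constants, the functions $1-e^{-\theta y}$, $\theta ye^{-\theta y}$ and $\theta y\un_{\{\theta y<1\}}$ all integrate to $y^b$. Since $k^b\leq k^{1/4}$, we obtain (\ref{frac1}) with $\bE[S_s^b]$ in place of $\lambda\rho^d$. Now $k_s\leq e^{1-s/\rho^2}$ and $\lambda\geq1$, so $\bE[S_s^b]\leq C\lambda e^{-bs/\rho^2}\leq C\lambda\rho^d$. This proves (\ref{frac1}).

To get (\ref{frac2}), take $\Gamma=\{(t,x)\}$ and $\tau=t$. Then $S^X(t,x)\leq eS_t$, and (\ref{mean}) gives $\bE[A_t]\leq C\lambda\rho^{-2}\iint k^{1/4}\leq C\lambda\rho^d$.
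\end{proof}

\section{Proof of Theorem \ref{two}.}

\subsection{Proof of Theorem \ref{two} (\textit{i}).}\label{convsec}

We assume that $\cI(\Psi,d)<\infty$, we fix $T>0$ and we put $J=[T/3,2T/3]$. For $\tau\in J$ and $z\in\R^d$, let $\Pi_\mu^{\tau,z}$ be the mixture, with weight $\mu(dx)p_\tau(z-x)$, of the laws of the Brownian bridges from $(0,x)$ to $(\tau,z)$. Its mass $\mu p_\tau(z)$ is bounded. On paths restricted to $[0,s]$, with $s<\tau$, it has density $p_{\tau-s}(z-\xi_s)$ with respect to $\Pi_\mu$.

The following lemma states that one can add to a superprocess a line of descent that ends on a prescribed curve, without creating a singular law.

\begin{lemma}\label{ac}
For every finite measure $\mu$ and every continuous path $B:[0,T]\to\R^d$, the measure
$$\mathbb Q^B_\mu=\int_Jd\tau\int\Pi_\mu^{\tau,B_\tau}(d\xi)\ \bP\big(X+I^{\xi,0,\tau}\in\cdot\,\big)$$
is absolutely continuous with respect to $\bbP_\mu$. Here $X$ has law $\bbP_\mu$ and is independent of the immigration.
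\end{lemma}

\begin{proof}
Let $\bQ$ be the finite measure that governs $\tau$, $\xi$, $X$ and the immigration in this formula. We introduce the potential
$$h(s,x)=\int_J\un_{\{t>s\}}\,p_{t-s}(B_t-x)\,dt$$
and we first show that
\begin{equation}\label{energy}
\bQ\textrm{-a.e.},\qquad h(s,\xi_s)<\infty\ \textrm{ for a.e.~}s\in[0,\tau]\qquad\textrm{and}\qquad\int_0^\tau\Psi'\big(h(s,\xi_s)\big)\,ds<\infty .
\end{equation}
Set $G(r)=\int_r^{2T}v^{-d/2}dv$. If $T/6\leq s<\tau$, the density of $\xi_s$ under $\Pi_\mu^{\tau,B_\tau}$ is at most $Cp_{\tau-s}(B_\tau-\cdot)$. Therefore
$$\int\Pi_\mu^{\tau,B_\tau}(d\xi)\,h(s,\xi_s)\leq C\int_s^Tp_{(t-s)+(\tau-s)}(B_t-B_\tau)\,dt\leq C\,G(\tau-s).$$
The bound $CG(\tau-s)$ also holds for $s\leq T/6$, since $h$ is bounded there and $G(\tau-s)\geq G(T)$. By the second inequality of (\ref{elem}), applied with $\lambda=G(\tau-s)$, the $\bQ$-integral of $\int_0^\tau\Psi'(h(s,\xi_s))ds$ is at most $C\int_0^T\Psi'(G(r))dr$. If $d\leq2$, this is finite because $G$ is integrable and $\Psi'$ grows at most linearly. If $d\geq3$, then $G(r)\leq2r^{1-d/2}$, so $\Psi'(G(r))\leq6F(r^{1-d/2})$ by (\ref{elem}), and we conclude by (\ref{test}). This proves (\ref{energy}).

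For $\ee\in[0,T/6]$, let $X^\ee$ be the sum of $X$ and of the immigrants that arrive before time $\tau-\ee$. As $\ee\downarrow0$, $X^\ee$ increases to $X^0$, so it converges vaguely. For $\ee>0$ we define the functional
$$V_\ee(X)=\int_Je^{\alpha(t-\ee)}\big\la X_{t-\ee},p_\ee(B_t-\cdot)\big\ra\,dt .$$
By the Palm formula (\ref{palm}), \textit{the law of $X^\ee$ under $\bQ$ has density $V_\ee$ with respect to $\bbP_\mu$.}

Let $\theta\in(0,1)$. The functional $\theta e^{-\alpha T}V_\ee$ is of the type considered in (\ref{lap}). Since $\Psi\geq0$, the corresponding function $u$ satisfies $u\leq\theta h$. Thus (\ref{lap}) and (\ref{lapI}) give
$$\bQ\Big[1-\exp\big(-\theta e^{-\alpha T}V_\ee(X^\ee)\big)\Big]\leq\bQ\Big[1\wedge\Big(\theta\la\mu,h(0,\cdot)\ra+\int_0^\tau\big(\Psi'(\theta h(s,\xi_s))-\alpha\big)ds\Big)\Big].$$
The right side does not depend on $\ee$, and it tends to $0$ with $\theta$ by (\ref{energy}) and dominated convergence. Consequently $\eta(R):=\sup_{\ee>0}\bQ(V_\ee(X^\ee)>R)$ tends to $0$ as $R\to\infty$. For every open set $O$ of Radon measures,
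$$\bQ(X^0\in O)\leq\liminf_{\ee\to0}\bQ(X^\ee\in O)\leq R\,\bbP_\mu(O)+\eta(R).$$
The lemma follows by outer regularity of $\bbP_\mu$.
\end{proof}

We now perform the exchange. Let $\widehat\bQ$ be the finite non-zero measure under which $(\tau,z,\xi^1,\xi^2)$ is distributed according to
$$\un_J(\tau)\,d\tau\,dz\ \Pi_{\mu_1}^{\tau,z}(d\xi^1)\,\Pi_{\mu_2}^{\tau,z}(d\xi^2)$$
and, given these, $\xi^3$ is a Brownian motion on $[\tau,T]$ started from $z$. Given the three paths, let $Y^\circ,Z^\circ,I^1,I^2,I^3$ be independent, where $Y^\circ$ and $Z^\circ$ have laws $\bbP_{\mu_1}$ and $\bbP_{\mu_2}$ and where $I^i$ is the immigration along $\xi^i$. Consider the two couples
\begin{equation}\label{couples}
\big(Y^\circ+I^1+I^3,\ Z^\circ+I^2\big)\qquad\textrm{and}\qquad\big(Y^\circ+I^1,\ Z^\circ+I^2+I^3\big).
\end{equation}
We claim that both have laws that are absolutely continuous with respect to $\bbP_{\mu_1}\otimes\bbP_{\mu_2}$. By symmetry we only treat the first. Let $B$ be the concatenation of $\xi^1$ and $\xi^3$. By the Markov property of Brownian motion at time $\tau$, the law of the first couple is
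$$\int\Pi_{\mu_1}(dB)\ \bP\big(Y^\circ+I^{B,0,T}\in\cdot\,\big)\otimes\mathbb Q^B_{\mu_2}.$$
Let $N$ be a Borel set that is null for $\bbP_{\mu_1}\otimes\bbP_{\mu_2}$. For $y$ outside a $\bbP_{\mu_1}$-null set $N'$, the section $N_y$ is $\bbP_{\mu_2}$-null. By Lemma \ref{ac} it is then $\mathbb Q^B_{\mu_2}$-null for every $B$. By (\ref{palm}), $\int\Pi_{\mu_1}(dB)\,\bP(Y^\circ+I^{B,0,T}\in N')=0$. This proves the claim.

The two couples in (\ref{couples}) have the same sum. Hence, if a functional of $(Y,Z)$ is $\bbP_{\mu_1}\otimes\bbP_{\mu_2}$-a.s.~equal to a function of $Y+Z$, it takes $\widehat\bQ$-a.e.~the same value on both. For the functional $(Y_t)_{t\in[0,T]}$, this would mean that $I^3$ vanishes on $[0,T]$, which is false since $\Psi$ is not linear.

Suppose finally that $\Psi$ is of infinite variation type. After time $T$, the masses of $I^3$ and of $Y^\circ+Z^\circ+I^1+I^2$ evolve as independent CSBP, and $\widehat\bQ(|I^3_T|>0)>0$. By (\ref{eve}), the former prevails over the latter on a set of positive measure. On this set, the first component prevails in the first couple of (\ref{couples}) but not in the second. This completes the proof of Theorem \ref{two} (\textit{i}). \hfill$\blacksquare$

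\subsection{Proof of Theorem \ref{two} (\textit{ii}).}\label{divsec}

From now on $\cI(\Psi,d)=\infty$, and we use the notation of Section \ref{fracsec}.

\subsubsection{Preliminary lemmas.}

The divergence of the integral is used through the next lemma, which is proved in Section \ref{tubesec}.

\begin{lemma}\label{tube}
There is a deterministic sequence of scales $\rho\to0$ along which $\lambda\rho^d\to0$ and the following holds. Let $X$ be a superprocess, let $0<2s<T$, and let $W$ be an independent Brownian motion started from any point. Take
$$\Gamma=\big\{(t,W_{T-t})\,;\ t\in[2s,T]\big\}$$
in (\ref{kdef}). Then the variable $A_T$ defined by (\ref{Adef}) tends to $0$ in probability.
\end{lemma}

All limits in $\rho$ are taken along this sequence.

\begin{lemma}\label{cons}
(a) In the setting of Lemma \ref{tube}, for $b\in\{\frac14,\frac12\}$,
$$\rho^{-2}\int_{2s}^TS^X(t,W_{T-t})^b\,dt\longrightarrow0\quad\textrm{in probability.}$$
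(b) If $Y$ and $Z$ are independent superprocesses, then for each $t>0$, $Y_t$ and $Z_t$ are a.s.~mutually singular.
\end{lemma}

\begin{proof}
Let $\delta>0$. We condition on $W$ and we apply (\ref{frac1}) with $\tau=T\wedge\inf\{t\geq s:A_t\geq\delta\}$. Since $S^X(t,W_{T-t})\leq eS_t$ on $[2s,T]$, the quantity in (\textit{a}) exceeds $\sqrt\delta$ with probability at most $\bP(A_T\geq\delta)+C(\lambda\rho^d+\delta)/\sqrt\delta$. Letting $\rho$ and then $\delta$ go to $0$ proves (\textit{a}).

Let $\nu$ be the largest measure dominated by both $Y_t$ and $Z_t$, and let $R>0$. Then
$$\nu\big(B(0,R)\big)\leq C\rho^{-d}\int_{B(0,R+1)}\nu\big(B(x,\rho)\big)dx\leq\frac C{\lambda\rho^d}\int_{B(0,R+1)}\sqrt{S^Y(t,x)\,S^Z(t,x)}\,dx .$$
By independence and (\ref{frac2}), the right side has expectation at most $C\lambda\rho^d$, which tends to $0$. So $\nu=0$.
\end{proof}

\subsubsection{Uniqueness of the decomposition.}

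Given $X=Y+Z$, let $(Y',Z')$ be a conditionally independent copy of $(Y,Z)$. Then $Y'+Z'=X$, and it suffices to prove that $Z'=Z$ a.s. Indeed, the conditional law of $Z$ given $X$ is then a Dirac mass. We proceed in four steps.

\medskip
\noindent\textbf{Step 1: a common filtration.} Let $(\ccF_t)$ be the usual augmentation of the filtration generated by $(Y,Z,Y',Z')$. We check that $(Y,Z)$ and $(Y',Z')$ are $(\ccF_t)$-pairs. Let $U_1$ and $U_2$ be bounded functionals of $(Y_r,Z_r)_{r\leq t}$, and let $U_2'$ be the functional $U_2$ evaluated on the primed couple. The process $X$ is Markov in the filtration of $(Y,Z)$, so $\bE[U_2\,|\,X]$ only depends on $(X_r)_{r\leq t}$. For a bounded functional $\Phi$ of $(Y,Z)$, conditional independence gives
$$\bE[\Phi\,U_1U_2']=\bE\big[\Phi\,U_1\,\bE[U_2|X]\big].$$
On the right, and hence on the left, $\Phi$ can be replaced by its conditional expectation given $(Y_r,Z_r)_{r\leq t}$. Thus the primed past does not alter the conditional law of the unprimed future. As usual, this extends to the augmented filtration by right-continuity. The claim follows by symmetry.

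\medskip
\noindent\textbf{Step 2: a conservation law.} Let $q_r(y)\in[0,1]$ be the upper limit of $Z'_{r-}(Q)/X_{r-}(Q)$ along the dyadic cubes $Q$ that contain $y$, with $0/0=0$. This is a predictable function. By Lemma \ref{cons} (\textit{b}), a.s.~for almost every $r$,
$$Z'_r=q_rY_r+q_rZ_r,\qquad q_r=1\ \ Z'_r\textrm{-a.e.},\qquad q_r=0\ \ Y'_r\textrm{-a.e.}$$
Let $\psi\in C_c^\infty((0,\infty)\times\R^d)$. By Lemma \ref{mm} (\textit{a}) and (\textit{b}),
$$M^{Z'}(\psi)=M^{Z'}(q\psi)+M^{Y'}(q\psi)=M^X(q\psi)=M^Y(q\psi)+M^Z(q\psi).$$
We set
$$\cE^Y(\psi)=\int_0^\infty\la Y_r,q_rL\psi_r\ra\,dr+M^Y(q\psi),$$
and we define $\cE^Z(\psi)$ in the same way. Then (\ref{mp}), written for $Z'$, becomes
\begin{equation}\label{conserv}
\cE^Y(\psi)=-\,\cE^Z(\psi).
\end{equation}

For $t>0$ and $x\in\R^d$, we apply this to $\psi^{t,x}_r(y)=\varphi_\rho(r-t,y-x)$. This function is supported in $(t,t+\rho^2)\times B(x,\rho)$, and it satisfies $|\psi^{t,x}|\leq C\rho^{-d-2}$ and $|L\psi^{t,x}|\leq C\rho^{-d-4}$. Since $P_r\un_{B(x,\rho)}\leq Ce^{-|\cdot-x|/\rho}$ for $r\leq\rho^2$,
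$$\bE\Big[\int_t^{t+\rho^2}Y_r\big(B(x,\rho)\big)\,dr\,\Big|\,\ccF_t\Big]\leq C\rho^2\lambda^{-1}S^Y(t,x).$$
Recall that $\Psi(\lambda)=K\lambda\rho^{-2}$. By Lemma \ref{mm} (\textit{c}), and writing $S^Y$ for $S^Y(t,x)$, we get
$$\bE\big[|\cE^Y(\psi^{t,x})|\,\big|\,\ccF_t\big]\leq\frac C{\lambda\rho^{d+2}}\Big(S^Y+\sqrt{S^Y}\Big).$$
By (\ref{conserv}), the same quantity obeys the same bound with $S^Z$ instead of $S^Y$. Since $S^Y\wedge S^Z\leq(S^YS^Z)^{1/2}$,
\begin{equation}\label{key}
\bE\big[|\cE^Y(\psi^{t,x})|\,\big|\,\ccF_t\big]\leq\frac C{\lambda\rho^{d+2}}\sum_{b\in\{1/4,1/2\}}S^Y(t,x)^b\,S^Z(t,x)^b .
\end{equation}

\medskip
\noindent\textbf{Step 3: conditioning on $Z$.} Let $\Xi(dr,dy)=q_r(y)Y_r(dy)dr$. This is the part of $Y$ that the second decomposition attributes to $Z'$. Let $\nu$ be the mean measure of $\Xi$ under a regular conditional law given $Z$. Since $\Xi$ is dominated by $Y$, which is independent of $Z$, we have $\nu\leq\mu_1p_r(y)\,dy\,dr$. We define the smooth functions
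$$m(t,x)=\la\nu,\psi^{t,x}\ra\qquad\textrm{and}\qquad\epsilon(t,x)=\la\nu,L\psi^{t,x}\ra .$$
We fix $0<2s<T$, and we let the constants depend on $s$. On $[2s,T]\times\R^d$, the derivatives of $m$ are bounded for each fixed $\rho$, and
\begin{equation}\label{heat}
0\leq m\leq C\quad\textrm{uniformly in $\rho$},\qquad\big(\tfrac12\Delta-\partial_t\big)m=\epsilon+\alpha m\geq-|\epsilon| .
\end{equation}
By Lemma \ref{mm} (\textit{a}), for each $(t,x)$ we a.s.~have $\epsilon(t,x)=\bE[\cE^Y(\psi^{t,x})\,|\,Z]$. Let $(\ccF^Z_t)$ be the filtration of $Z$. We condition (\ref{key}) on $\ccF_t^Z$ and we integrate out $Y$ by means of (\ref{frac2}). For $t\geq2s$, this gives
\begin{equation}\label{source}
\bE\big[|\epsilon(t,x)|\,\big|\,\ccF^Z_t\big]\leq C\,V(t,x),\qquad\textrm{where}\quad V=\rho^{-2}\big((S^Z)^{1/4}+(S^Z)^{1/2}\big).
\end{equation}

Let $W$ be a Brownian motion started from a point $x$, independent of all the rest. Let $\delta>0$. Given $W$, the event $\{\int_{2s}^tV(r,W_{T-r})dr<\delta\}$ belongs to $\ccF_t^Z$. So (\ref{source}) implies
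$$\bE\Big[\int_{2s}^T|\epsilon(t,W_{T-t})|\,\un_{\{\int_{2s}^tV(r,W_{T-r})dr<\delta\}}\,dt\Big]\leq C\delta .$$
By Lemma \ref{cons} (\textit{a}), with probability tending to $1$ the indicator equals $1$ on the whole interval. Since $\delta$ is arbitrary,
\begin{equation}\label{small}
\int_{2s}^T|\epsilon(t,W_{T-t})|\,dt\longrightarrow0\quad\textrm{in probability.}
\end{equation}

\medskip
\noindent\textbf{Step 4: conclusion.} Given $Z$, we apply It\^o's formula to $r\mapsto m(T-r,W_r)$. We stop at time $T-2s$, or earlier if $\int_0^r|\epsilon(T-v,W_v)|dv$ reaches $\delta$. By (\ref{heat}),
\begin{equation}\label{ito}
\bE[m(T,x)]\leq\bE\big[m(2s,W_{T-2s})\big]+\delta+C\,\bP\Big(\int_{2s}^T|\epsilon(t,W_{T-t})|\,dt\geq\delta\Big).
\end{equation}
The measure $\Xi$ is dominated both by $Y$ and by $Z'$. Its mean therefore has a density $n(r,y)\leq\mu_1p_r(y)\wedge\mu_2p_r(y)$, and $\bE[m(t,x)]=\iint n\,\psi^{t,x}$. Put $\omega(r)=\int(\mu_1p_r\wedge\mu_2p_r)(y)\,dy$. The density of $W_{T-2s}$ is at most $(T-2s)^{-d/2}$, so (\ref{small}) and (\ref{ito}) yield
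\begin{equation}\label{final}
\limsup_{\rho\to0}\iint n\,\psi^{T,x}\leq(T-2s)^{-d/2}\sup_{0<r\leq3s}\omega(r).
\end{equation}
For every continuous $g:\R^d\to[0,1]$ we have $\omega(r)\leq\la\mu_1,P_rg\ra+\la\mu_2,P_r(1-g)\ra$. As $r\to0$, this tends to $\la\mu_1,g\ra+\la\mu_2,1-g\ra$, which can be made arbitrarily small because $\mu_1$ and $\mu_2$ are mutually singular. Thus $\omega(0+)=0$. Letting $s\to0$ in (\ref{final}), we see that $\iint n\,\psi^{T,x}\to0$ for all $T>0$ and $x\in\R^d$.

These functions of $(T,x)$ are mollifications of $n$, so they converge to $n$ in $L^1_{\rm loc}$. Hence $n=0$ and $\Xi=0$ a.s. It follows that $Z'_r=q_rZ_r\leq Z_r$ for almost every $r$. Since $Z$ and $Z'$ have the same mean and are cadlag, they coincide. This proves Theorem \ref{two} (\textit{ii}), subject to Lemma \ref{tube}. \hfill$\blacksquare$

\subsubsection{Proof of Lemma \ref{tube}.}\label{tubesec}

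Let $\mathrm{vol}$ denote the Lebesgue measure on $[0,T]\times\R^d$. The only property of $\Gamma$ that we need is
\begin{equation}\label{vol}
\forall r>0,\qquad\bE\big[\mathrm{vol}(D_r\leq4)\big]\leq Cr^d .
\end{equation}
To see it for $r\leq1$, cut $[2s,T]$ into at most $1+Tr^{-2}$ intervals of length at most $r^2$. Each of them contributes a set contained in a cylinder of duration $9r^2$, whose radius is $4r$ plus the oscillation of the path over the interval. By scaling, the mean volume of this cylinder is at most $Cr^{d+2}$. For $r\geq1$, a single cylinder of duration $T$ suffices.

Given $W$, let $u$ be associated by (\ref{lap}) with $f_t=\un_{[s,T]}(t)\,\lambda\rho^{-2}k_t^{1/4}$. Since $u_0\leq P_su_s$,
\begin{equation}\label{Au}
\bE\big[1-e^{-A_T}\big]\leq\bE\big[\la X_0,u_0\ra\big]\leq C\,\bE\Big[\int u_s(x)\,dx\Big].
\end{equation}
The functions $f$, $u$ and $\Psi(u)$ are bounded and integrable on $[s,T]\times\R^d$. We may therefore test the equation in (\ref{lap}) against any smooth $\zeta$ that equals $1$ outside a compact set. If moreover $\zeta(s,\cdot)=1$, we obtain
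\begin{equation}\label{weak}
\int u_s(x)\,dx=\int_s^T\!\!\!\int f\zeta+\int_s^T\!\!\!\int\Big(u\,\big(\tfrac12\Delta-\partial_t\big)\zeta-\Psi(u)\,\zeta\Big).
\end{equation}

\medskip
\noindent\textbf{The cut-off.} For $j\in\mathbb Z$, we set $r_j=4^{-j}$ and $\chi_j=\varphi_{r_j}*\un_{\{D_{r_j}<2\}}$. Then $\chi_j=1$ on $\{D_{r_j}\leq1\}$ and $\chi_j=0$ on $\{D_{r_j}\geq3\}$. Since $D_{r_{j+1}}\geq4D_{r_j}$, the closed shells $\Sigma_j=\{1\leq D_{r_j}\leq3\}$ are disjoint, and $\chi_j$ is locally constant outside $\Sigma_j$. There is a constant $C_0\geq1$, depending only on $\varphi$, such that
$$|\partial_t\chi_j|+|\Delta\chi_j|+|\nabla\chi_j|^2\leq C_0\,r_j^{-2}.$$
Fix an integer $\ell\geq1$. Starting from $z_\ell=1$, we define recursively, for $j\geq\ell$,
\begin{equation}\label{rec}
\lambda_j=\ell^{-1}z_j^{-1/2}\,r_j^{2-d},\qquad a_j=C_0^{-1}\big(1\wedge r_j^2F(\lambda_j)\big),\qquad z_{j+1}=z_je^{-a_j}.
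\end{equation}
As $a_j\leq1$, we have $z_j^c-z_{j+1}^c\geq\frac c2\,z_j^ca_j$ for every $c\in(0,1]$. Hence
\begin{equation}\label{tele}
\sum_{j\geq\ell}z_j^c\,a_j\leq2/c .
\end{equation}

We claim that $r_n^2F(\lambda_n)\geq K$ for some $n\geq\ell$. Suppose not. Then $r_j^2F(\lambda_j)\leq C_0Ka_j$ for all $j\geq \ell$. With $\kappa=2/(d-2)$ as in (\ref{test}),
$$F(\lambda_j)\,\lambda_j^{-\kappa}=\ell^{\kappa}z_j^{\kappa/2}\,r_j^2F(\lambda_j)\leq C_0K\ell^\kappa\,z_j^{\kappa/2}a_j ,$$
and this is summable by (\ref{tele}). But $\lambda_{j+1}/\lambda_j$ lies between $4^{d-2}$ and $2\cdot4^{d-2}$, and $F$ is increasing. So $\int^\infty F(\lambda)\lambda^{-1-\kappa}d\lambda<\infty$, which contradicts $\cI(\Psi,d)=\infty$.

Let $n$ be the first such index. The $\ell$-th term of our sequence of scales is $\rho=r_n$. It depends only on $\ell$, $\Psi$ and $\varphi$, and it tends to $0$ as $\ell\to\infty$. By (\ref{lambda}), $\lambda\leq\lambda_n$. Therefore
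$$\lambda\rho^d\leq\ell^{-1}z_n^{-1/2}r_n^2\leq\ell^{-1}e^{n/2}16^{-n}\leq1/\ell ,$$
which is the first assertion of the lemma. We now choose
$$\zeta=\exp\Big(-\sum_{j=\ell}^{n-1}a_j\chi_j\Big).$$
If $\ell$ is so large that $3r_\ell^2\leq s$, then $\zeta(s,\cdot)=1$ and (\ref{weak}) applies. On $\{D_{r_j}\leq4\}$ we have $\chi_i=1$ for all $i<j$. Thus, with the convention $z_j=1$ for $j<\ell$,
\begin{equation}\label{zeta}
\forall j\leq n,\qquad\zeta\leq z_j\leq e^{n-j}z_n\quad\textrm{on}\quad\{D_{r_j}\leq4\}.
\end{equation}

\medskip
\noindent\textbf{The second term of (\ref{weak}).} Outside the shells $\Sigma_j$, $\ell\leq j<n$, the function $\zeta$ is locally constant and the integrand is nonpositive. On $\Sigma_j$, the integrand is at most $u\zeta\,(C_0a_jr_j^{-2}-F(u))$. By (\ref{rec}), $C_0a_jr_j^{-2}\leq F(\lambda_j)$, so this is nonpositive where $u\geq\lambda_j$. Where $u<\lambda_j$, it is at most $C_0\lambda_jz_ja_jr_j^{-2}$ by (\ref{zeta}). By (\ref{vol}) and (\ref{tele}), the second term has expectation at most
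$$C\sum_{j\geq\ell}\lambda_jz_ja_jr_j^{d-2}=\frac C\ell\sum_{j\geq\ell}z_j^{1/2}a_j\leq\frac C\ell\,.$$

\medskip
\noindent\textbf{The first term of (\ref{weak}).} We split space-time into $\{D_{r_n}\leq4\}$ and the sets $\{D_{r_{n-i}}\leq4<D_{r_{n-i+1}}\}$, $i\geq1$. On the $i$-th of these sets $D_\rho>4^i$, so that $k^{1/4}\leq C\exp(-4^{i-1})$ by (\ref{kbound}). By (\ref{zeta}) and (\ref{vol}), the first term has expectation at most
$$C\lambda_n\rho^{-2}\,z_n\,\rho^d\Big(1+\sum_{i\geq1}e^i\,4^{id}\exp(-4^{i-1})\Big)\leq\frac C\ell\,z_n^{1/2}\leq\frac C\ell\,.$$

None of the constants $C$ depends on $\ell$. By (\ref{Au}) and (\ref{weak}), $\bE[1-e^{-A_T}]\leq C/\ell$, and the lemma is proved. \hfill$\blacksquare$

\section{Proof of Theorem \ref{main}.}\label{mainsec}

\paragraph{Proof of Theorem \ref{main} (\textit{i}).} Assertion (\textit{i-b}) is Theorem \ref{two} (\textit{i}), applied to the decomposition (\ref{branch}) with $s=0$ and $G=\{w(0)\notin A\}$.

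For (\textit{i-a}), let $0<s<t$ and let $A$ be a half-space. Write $X$ as the sum of two independent superprocesses started from $\mu/2$. By (\ref{mean}), at time $s$ the first charges $A$ with positive probability, and the second charges $A^c$ with positive probability. So the event $E=\{X_s(A)>0,\ X_s(A^c)>0\}$ has positive probability. Let $(Y,Z)$ be given by (\ref{branch}) with $G=\{w(s)\in A\}$. If $\ccH_t=\ccX_t$, then $(Y_r)_{r\leq t-s}$ is a.s.~a measurable function of $(X_r)_{r\leq s}$ and of $Y+Z$. Conditionally on $\ccH_s$ and on the event $E$, this contradicts Theorem \ref{two} (\textit{i}). \hfill$\blacksquare$

\paragraph{Proof of Theorem \ref{main} (\textit{ii}).} Let $0\leq t_1<t_2<\cdots$ and let $A_1,A_2,\ldots$ be Borel subsets of $\R^d$. We set $Z^0=X$ and, for $n\geq 1$ and $t\geq t_n$,
$$Z^n_t=H_t\big(w(t_1)\in A_1,\ldots,w(t_n)\in A_n\,;\ w(t)\in\cdot\,\big).$$
We show by induction that $Z^n$ is $\ccX_\infty$-measurable and that $Z^n_t$ and $X_t-Z^n_t$ are a.s.~mutually singular for each $t>t_n$. For $n=0$, both properties trivially hold at all times.

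Assume them at rank $n-1$. The measure $Z^n_{t_n}$ is the restriction of $Z^{n-1}_{t_n}$ to $A_n$. It is thus $\ccX_\infty$-measurable, and singular with respect to $X_{t_n}-Z^n_{t_n}$. Conditionally on these two measures, $Z^n$ and $X-Z^n$ evolve after time $t_n$ as independent superprocesses, by (\ref{branch}). By Theorem \ref{two} (\textit{ii}), whose conclusion is obvious if one of the initial measures vanishes, the conditional law of $Z^n$ given $Z^n_{t_n}$ and $X_{t_n+\cdot}$ is a.s.~a Dirac mass. So $Z^n$ is $\ccX_\infty$-measurable. The singularity at later times is Lemma \ref{cons} (\textit{b}).

The measure $H_t$ is determined by countably many of the masses $|Z^n_t|$, so it is $\ccX_\infty$-measurable. Hence $\ccH_t\subset\ccX_\infty$. Since $X$ is Markov with respect to $(\ccH_t)$, any bounded $\ccH_t$-measurable variable $U$ satisfies $U=\bE[U|\ccX_\infty]=\bE[U|\ccX_t]$. This proves (\textit{ii-a}). Finally, $\Psi$ is of infinite variation type by (\ref{test}), so there is an Eve by (\ref{eve}). The event that she is born in $A$ belongs to $\ccH_\infty=\ccX_\infty$, which is (\textit{ii-b}). \hfill$\blacksquare$

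\end{document}
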